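\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\i}{\mathbf i}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathfrak F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cost}{\mathfrak c}
\newcommand{\UU}{\mathcal U}
\newcommand{\an}{\mathsf a}
\newcommand{\g}{\mathsf g}
\newcommand{\kk}{\mathsf k}
\newcommand{\V}{\mathbf V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
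\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}

\title[Operator entanglement and the Bethe ansatz]{Operator entanglement and classical simulation\\ for chains solvable by coordinate Bethe ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Bethe ansatz makes the real-time dynamics of a family of interacting quantum chains tractable at any density. The chains are the self-adjoint nearest-neighbor systems diagonalized by the $q$-Hahn eigenfunctions of Borodin, Corwin, Petrov and Sasamoto, with $0<q<1$. They include the $q$-Boson hopping model.

On states with at most $N$ particles, and up to an error $\eps$ in operator norm, a local operator evolved for time $t$ is a combination of tensor products across any cut, of total weight $\exp(C\log^{12}((N+|t|)/\eps))$. Its operator entanglement is therefore polylogarithmic in time. Up to the power of the logarithm, this proves for these chains the slow growth conjectured for interacting integrable systems. We also give a deterministic classical algorithm which computes local observables at time $t$, starting from an arbitrary configuration, in quasi-polynomial time.
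\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Knowing the eigenfunctions of a system is not the same as being able to follow its dynamics. For independent particles the Fourier transform achieves both. For the $q$-Hahn system of Povolotsky \cite{Pov}, the first task was completed by Borodin, Corwin, Petrov and Sasamoto \cite{BCPS}. Their Plancherel theory expresses the evolution of $k$ particles from any initial data as a $k$-fold integral of a sum over $k!$ permutations. Such formulas collapse for a few special initial data. For general data, with $k$ comparable to the time, it is not clear that they make the problem any easier than it is without a Bethe ansatz.

For quantum chains this question has a precise form. A local operator $O$ evolves into $O(t)=e^{\i tH}Oe^{-\i tH}$, which occupies about $|t|$ sites. To write $O(t)$ as a sum of tensor products across a cut, one generally expects to need exponentially many terms. Prosen and \v Znidari\v c \cite{PZ} observed numerically that polynomially many can suffice in an integrable case. The corresponding entropy, the \emph{operator entanglement}, grows at most logarithmically for the free fermion chains of \cite{PP,Dub}. Alba, Dubail and Medenjak \cite{ADM} proposed that the same holds in generic interacting integrable systems.

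They proved this for the Rule 54 cellular automaton (see also \cite{KMPV}), in which solitons have two velocities and one time delay. Exact results also exist for certain dual-unitary circuits \cite{BKP}. For Hamiltonians whose scattering depends on continuous rapidities, the evidence has been numerical or heuristic, and we know of no published bound better than the general one. The extension of the Rule 54 argument to such models is posed as an open problem in \cite{ADM}. Integrability alone cannot be the reason for logarithmic growth, since there are solvable models with growth of order $\sqrt t$ \cite{Poz,TD}.

In this paper we prove a polylogarithmic bound for the unitary form of the $q$-Hahn system, and we turn it into an algorithm.

\subsection{Main results for the $q$-Hahn chain}

Fix $0<q<1$ and $0\le s<1$, and write $(a;q)_m=\prod_{i=0}^{m-1}(1-aq^i)$. Each site of $\Z$ carries a copy of $\ell^2(\Z_{\ge0})$, with operators
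\[
n\ket m=m\ket m,\qquad b\ket m=\Big(\frac{\mm(m-1)}{\mm(m)}\Big)^{1/2}\ket{m-1},\qquad b\ket0=0,\qquad \mm(m):=\frac{(s^2;q)_m}{(q;q)_m}.
\]
The Hamiltonian is
\begin{equation}\label{H}
H=\sum_{x\in\Z}\bigg[\sum_{j\ge1}\frac{(-s)^{j-1}}{1-q^j}\Big((b_{x-1}^\dagger b_x)^j+(b_x^\dagger b_{x-1})^j\Big)+2s\sum_{0\le i<n_x}\frac{q^i}{1-s^2q^i}\bigg].
\end{equation}
The powers of $b$ are uniformly bounded, so this is a bounded nearest-neighbor interaction. For $s=0$ it is the $q$-Boson hopping model \cite{BIK}, a lattice version of the repulsive Lieb--Liniger gas. For $s>0$ it is a self-adjoint form of the continuous-time $q$-Hahn generator, whose relation to the non-compact XXZ chain is explained in \cite{Fra}.

A \emph{local operator} is a polynomial in finitely many of the $b_x$, $b_x^\dagger$ and $f(n_x)$, with $f$ bounded. Let $\HH$ be the Hilbert space spanned by the finite configurations, and let $\Pi_N$ project onto those with at most $N$ particles. A cut between two sites gives a factorization $\HH=\HH_+\otimes\HH_-$ into right and left parts. The \emph{cost} of an operator $X$ across this cut is
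\[
\cost_{N,\eps}(X):=\inf\Big\{\sum_i\|A_i\|\|B_i\|\ :\ \Big\|\Pi_N\Big(X-\sum_iA_i\otimes B_i\Big)\Pi_N\Big\|\le\eps\Big\},
\]
where the sums are finite. Our results, for any local operator $O$, are as follows.

\begin{enumerate}[\bf1.]
\item {\bf(Quasi-polynomial cost; Theorem \ref{thm:main})} Across every cut,
\[
\cost_{N,\eps}(O(t))\le\exp\Big(C\log^{12}\frac{N+|t|+1}{\eps}\Big).
\]
The error is measured in operator norm, so no assumption is made on the state.
\item {\bf(Operator entanglement; Corollary \ref{cor:entropy})} At infinite temperature and any density, the operator entanglement of $O(t)$ is at most $C\log^{12}(|t|+2)$.
\item {\bf(Classical simulation; Theorem \ref{thm:alg})} Start from any configuration with bounded occupation numbers. The expectation of $O$ at time $t$ can be computed within $\eps$ by a deterministic algorithm in time $\exp(C\log^{a}((|t|+2)/\eps))$, where $a$ is an absolute constant.
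\end{enumerate}

\subsection{Method and connections}

The Plancherel theorem provides a unitary map $W$ from $\HH$ to a free fermion Fock space, where the time evolution is a one-body operator. The map $W$ is highly non-local. Our main observation is that its non-locality across a given cut is carried by logarithmically many collective variables, the low power sums of the rapidities on the two sides. After a Gaussian localization in these variables, the physical cut becomes exactly a free fermion cut along a curve in the one-particle phase space (Proposition \ref{prop:cut}). Terms belonging to distant curves are almost orthogonal (Lemma \ref{lem:orth}). The Hall--Littlewood Cauchy identity then expresses local operators through few Gaussian operators (Proposition \ref{prop:local}).

Several ingredients have well-known ancestors. The linearization of scattering factors by Gaussian integration is in the spirit of Korepin's dual fields \cite{Kor}. What we add is that each term is bounded in norm. The state-dependent curve is a quantum counterpart of the change of coordinates of generalized hydrodynamics \cite{DSY}, and the overall plan resembles the scenario proposed in \cite{ADM}. Lemma \ref{lem:comm} is an estimate of Landau--Widom type \cite{LW}, which we prove by a displacement rank argument as in \cite{BT}. The algorithm is a variant of time-evolving block decimation \cite{Vid} that uses the soft thresholding of \cite{BS}.

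\subsection{Further directions}

We obtain a power of the logarithm, not the conjectured first power. We have not tried to optimize the exponent $12$, and the algorithm is not meant to be practical. The proof uses the absence of bound states, so it does not cover the spin-$\frac12$ XXZ chain. The constants depend on $q$, so the Lieb--Liniger limit is not covered either.

\subsection{Outline}

In \S\ref{sec:W} we define $W$, and in \S\ref{sec:cut} we decompose it across a cut. In \S\ref{sec:gauss} we bound the cost of Gaussian operators, and in \S\ref{sec:local} we express local operators through them. The entanglement bounds are proved in \S\ref{sec:main}, and the algorithm is given in \S\ref{sec:alg}.

Constants $C,C_0,C_1,\dots$ depend only on $q$, $s$ and, where it appears, $O$. The value of $C$ may change from line to line. Throughout, $L\ge2$ is a parameter and $N\le e^L$. Unless stated otherwise, the cut lies between the sites $-1$ and $0$. The trace norm is denoted by $\|\cdot\|_1$.

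\section{Definition of the Bethe transform}\label{sec:W}

\subsection{Fock space}

Integrals over the unit circle $\T$ use normalized Haar measure. Let $\hh=L^2(\T)$, let $\hh_+$ be spanned by the modes $z^j$ with $j\ge0$, and let $\hh_-$ be its orthogonal complement. Let $P$ project onto $\hh_+$, and put $P^\perp=1-P$. Functions on $\T$ are identified with multiplication operators.

The Fock space $\FF=\bigoplus_k\Lambda^k\hh$ consists of antisymmetric functions, with squared norm $\frac1{k!}\int|F|^2$. The annihilation operators $\an(g)F=\int\overline{g(\zeta)}F(\zeta,\cdot)$ have norm $\|g\|$. On $\Lambda^k\hh$ we put $\Gamma(K)=K^{\otimes k}$, and we define $d\Gamma$ by $\Gamma(e^X)=e^{d\Gamma(X)}$. Recall that $\|d\Gamma(X)\|\le\|X\|_1$.

The wedge product $\mu$ is the signed sum over shuffles of two groups of variables. It identifies $\FF$ with $\FF_+\otimes\FF_-$, the product of the Fock spaces over $\hh_\pm$. If $K$ commutes with $P$, then $\Gamma(K)$ is an elementary tensor. So are $\an(g)$ and $\an^\dagger(g)$ when $g$ lies in $\hh_+$ or in $\hh_-$.

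If $R=\sum_j\lambda_j|g_j\rangle\langle g_j'|$ with unit vectors $g_j,g_j'$ and summable $\lambda_j\ge0$, then multilinearity gives
\begin{equation}\label{expand}
\Gamma(K+R)=\sum_{r\ge0}\ \sum_{j_1<\dots<j_r}\lambda_{j_1}\cdots\lambda_{j_r}\,\an^\dagger(g_{j_1})\cdots\an^\dagger(g_{j_r})\,\Gamma(K)\,\an(g'_{j_r})\cdots\an(g'_{j_1}).
\end{equation}
In particular $\|\Gamma(K+R)-\Gamma(K)\|\le\|\Gamma(K)\|(e^{\|R\|_1}-1)$.

\subsection{Eigenfunctions}

Let $\xi(z)=(z-s)/(1-sz)$. For a configuration $x=(x_1\ge\dots\ge x_k)$ with occupation numbers $n_y$, put $\mm(x)=\prod_y\mm(n_y)$ and
\[
\Psi_x(z)=\sum_{\sigma\in S(k)}\sigma\bigg(\prod_{i<j}\frac{z_i-qz_j}{z_i-z_j}\prod_{i=1}^k\frac{\xi(z_i)^{x_i}}{1-sz_i}\bigg).
\]
We use two results of \cite{BCPS}, namely Corollary 3.13 and Proposition 5.9 there. We take $\nu=s^2$, replace the spectral variables of that paper by $1/(sz_i)$, and choose the circle of radius $1/s$ as the large contour. The first result then reads
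\begin{equation}\label{orth}
\frac{(1-q)^k\mm(x)}{k!}\int_{\T^k}\prod_{i<j}\Big|\frac{z_i-z_j}{z_i-qz_j}\Big|^2\,\Psi_x\overline{\Psi_{x'}}=\mathbf 1_{x=x'}.
\end{equation}
The second is the eigenrelation for the $q$-Hahn operator:
\begin{equation}\label{hahn}
\prod_{i=1}^k\frac{z_i-a}{z_i-s}\,\Psi_x=\sum_{0\le j_y\le n_y}\ \prod_y\bigg[\frac{(as;q)_{n_y-j_y}\,(q;q)_{n_y}}{(s^2;q)_{n_y}(q;q)_{j_y}(q;q)_{n_y-j_y}}\prod_{0\le i<j_y}(sq^i-a)\bigg]\Psi_{x'}.
\end{equation}
Here $x'$ is obtained from $x$ by moving $j_y$ particles from $y$ to $y-1$, for every $y$. Identity \eqref{hahn} is polynomial in $a$, so it holds for all $a\in\C$. Both identities extend to $s=0$ by continuity.

\subsection{Charges and the transform}

The \emph{charges} of $z\in\T^k$ are the numbers $p_m=(q^m/m)^{1/2}\sum_iz_i^m$, $m\ge1$. We regard $p=(p_m)$ as a vector in $\ell^2$, with $\ip ab=\sum a_m\overline{b_m}$. Then
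\[
|p_m|\le kq^{m/2},\qquad e^{|p|^2}=(1-q)^{-k}\prod_{i<j}|z_i-qz_j|^{-2}.
\]
For a finitely supported sequence $\eta$, put $f_\eta(z)=\sum_m(q^m/m)^{1/2}\,\overline{\eta_m}\,z^m$. Thus $e^{\ip p\eta}=\Gamma(e^{f_\eta})$. With $\V(z)=\prod_{i<j}(z_i-z_j)$, the \emph{Bethe transform} is
\[
W\ket x:=(1-q)^k\,\mm(x)^{1/2}\,e^{|p|^2/2}\,\V(z)\Psi_x(z).
\]
On the $k$-particle sector of $\HH_+$ and the $l$-particle sector of $\HH_-$, respectively, define
\[
F_+:=e^{-|p|^2/2}W,\qquad F_-:=\Gamma(z^{-l})\,e^{-|p|^2/2}W.
\]
Let $\mathcal T$ be the translation by one site to the right.

\begin{proposition}\label{prop:W}
The map $W\colon\HH\to\FF$ is unitary, and
\[
W\mathcal TW^\dagger=\Gamma(\xi),\qquad WHW^\dagger=d\Gamma(\mathsf e),\qquad \mathsf e(z):=2\Re\frac1{z-s}.
\]
The maps $F_+$ and $F_-$ are bijections onto $\Lambda^k\hh_+$ and $\Lambda^l(\bar z\hh_-)$, respectively.
\end{proposition}

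\begin{proof}
By \eqref{orth}, $W$ is an isometry. If $0\le x_i\le d$ for all $i$, then $\Psi_x\prod_i(1-sz_i)$ has poles only at $\xi(z_i)=\infty$, of order at most $d$. It is thus a symmetric polynomial in the $\xi(z_i)$ of degree at most $d$ in each variable. These functions are linearly independent, and their number equals the dimension of that space, so they span it. Hence $F_+$ has dense range in $\Lambda^k\hh_+$. The range is closed because $e^{|p|^2}$ is bounded above and below. For $F_-$, argue with $1/\xi$ and use
\[
\V(z)\prod_i(z_i-s)^{-1}=\pm\V(\bar z)\prod_iz_i^{l-2}(1-s\bar z_i)^{-1}.
\]

Clearly $W\mathcal T=\Gamma(\xi)W$. Since $\bigcup_d\xi^{-d}\hh_+$ is dense in $\hh$, the map $W$ is onto. Finally, differentiate \eqref{hahn} at $a=s$. In the expansion of $\sum_i(z_i-s)^{-1}\Psi_x$, moving $j$ particles from $y$ to $y-1$ has coefficient $\frac{(-s)^{j-1}}{1-q^j}\frac{\mm(n_y-j)}{\mm(n_y)}$. The diagonal coefficient is $s\sum_y\sum_{i<n_y}q^i/(1-s^2q^i)$. Inserting the factors $\mm(x)^{1/2}$ and adding the adjoint gives \eqref{H}.
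\end{proof}

Multiplication by $p_m$ preserves $\Lambda^k\hh_+$. It therefore induces an operator $\hat p_m$ on $\HH_+$, with $p_mF_+=F_+\hat p_m$. Since $W$ is an isometry, $\|\hat p_m\|\le kq^{m/2}$. The same holds for $\overline{p_m}$ on $\HH_-$.

\section{The cut formula}\label{sec:cut}

Put $M=\lceil C_0L\rceil$, with $C_0$ large. For $c,d\in\C^M$ define
\[
A^+_d:=e^{\ip pd-|d|^2/2}F_+,\qquad A_c^-:=e^{\ip cp-|c|^2/2}F_-.
\]
These operators map $\HH_\pm$ into $\FF_\pm$. Because $e^{|p|^2/2}F_\pm$ are isometries,
\begin{equation}\label{window}
\|A_d^+\|\le\sup_pe^{-|p-d|^2/2}\le1,\qquad \|A_c^-\|\le\sup_pe^{-|p-c|^2/2}\le1,
\end{equation}
where the suprema are over the possible values of the charges. For $\omega=(k,l,c,d)$, let $A_\omega$ be $A_d^+\otimes A_c^-$ on the sector with $k$ particles to the right of the cut and $l$ to the left, and zero on the other sectors. Put
\[
u_\omega(z):=z^l\exp\big(\i\Im f_{c-d}(z)\big).
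\]

\begin{proposition}\label{prop:cut}
There are finitely many indices $\omega$, with $k+l\le N$ and $|c|,|d|\le e^{CL}$, and there are numbers $\varrho_\omega$ with $\sum|\varrho_\omega|\le e^{CL^2}$, such that
\[
\Big\|W\Pi_N-\sum_\omega\varrho_\omega\,\Gamma(u_\omega)A_\omega\Big\|\le e^{-L}.
\]
\end{proposition}

\begin{proof}
Fix $k$ and $l$. Let $p^+$ and $p^-$ be the charges of the first $k$ and the last $l$ variables, and let $p=p^++p^-$. In the definition of $\Psi_x$, symmetrize first within each group. Since
\[
\prod_{i\le k<j}(z_i-qz_j)=e^{-\ip{p^-}{p^+}}\prod_{i\le k}z_i^l,
\]
we obtain on this sector
\begin{equation}\label{shuffle}
W=\Gamma(z^l)\,\mu\,\big[e^{|p|^2/2-\ip{p^-}{p^+}}\,F_+\otimes F_-\big].
\end{equation}

\smallskip\noindent\textbf{I. Removing the high charges.}
Define $\hat W$ by \eqref{shuffle}, keeping only the terms with $m\le M$ in the exponent. The new multiplier equals the old one times
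\[
\exp\sum_{m>M}\Big(-\tfrac12p_m\overline{p_m}+(p_m-p_m^+)(\overline{p_m}-\overline{p_m^-})\Big).
\]
Expand this exponential. Each term is a product of monomials in $(p,\bar p)$, in $p^+$ and in $\overline{p^-}$. The first monomial commutes with $\mu$. The other two act on $\HH_+$ and $\HH_-$, by the remark after Proposition \ref{prop:W}. Each term therefore contributes $W$ multiplied on both sides by bounded operators. As $\|W\|=1$, this gives
\[
\|\hat W-W\|\le\exp\Big(5N^2\sum_{m>M}q^m\Big)-1.
\]
For large $C_0$ this is at most $e^{-L}/2$, even after summation over $k$ and $l$.

\smallskip\noindent\textbf{II. Linearization.}
Now keep only the first $M$ coordinates of $p^\pm$. A Gaussian integration shows that
\[
1=\frac1{(2\pi^2)^{M}}\iint_{\C^M\times\C^M}e^{-|p^--c|^2/2-|p^+-d|^2/2+\i\Im\ip{p^--c}{p^+-d}}\,dc\,dd.
\]
Multiply by $e^{|p|^2/2-\ip{p^-}{p^+}}$. The total exponent under the integral becomes
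\[
\ip{p^+}d-\tfrac12|d|^2+\ip c{p^-}-\tfrac12|c|^2+\i\Im\ip p{c-d}+\i\Im\ip cd.
\]
Therefore
\[
\hat W=\frac1{(2\pi^2)^{M}}\iint e^{\i\Im\ip cd}\,\Gamma(u_\omega)A_\omega\,dc\,dd.
\]
We have $|p^\pm|\le CN$. By \eqref{window}, the region where $|c|$ or $|d|$ exceeds $e^{CL}$ is negligible. The remaining region has volume at most $e^{CL^2}$. Replace the integral by a Riemann sum, and sum over $k$ and $l$.
\end{proof}

\section{Entanglement of Gaussian operators}\label{sec:gauss}

\subsection{Curved cuts}

Consider functions $u=z^ne^{\i\theta}$, where $\theta=\sum\theta_mz^m$ is a real trigonometric polynomial. The \emph{degree} of $u$ is that of $\theta$, and its \emph{size} is $|n|+\sum|m||\theta_m|$. Let $\UU_L$ be the set of such $u$ with degree at most $L$ and size at most $e^L$. Put $Q_u=uP\bar u$. Fix $C_1$ so that all the $u_\omega$ of Proposition \ref{prop:cut} lie in $\UU_{C_1L}$.

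Functions commute with each other, so $\|[z^m,Q_u]\|_1=\|[z^m,P]\|_1=|m|$. By Duhamel's formula, $\|[v,Q_u]\|_1$ is at most the size of $v$. Two of the projections almost commute even when the sizes are large.

\begin{lemma}\label{lem:comm}
If $u\in\UU_L$, then $\|[P,Q_u]\|_1\le CL^3$.
\end{lemma}

\begin{proof}
Write $z=e^{\i\varphi}$ and $D=-\i\partial_\varphi$. The projection $Q=Q_u$ commutes with $uD\bar u=D-n-\theta'$. Thus $R:=[D,Q]=u[\theta',P]\bar u$ has rank at most $2L$ and Hilbert--Schmidt norm at most $Ce^{2L}$. In the basis of modes, the entries of $PQP^\perp$ are $R_{jk}/(j-k)$, for $j\ge0>k$.

Fix an integer $r\ge1$. For each $i<r$, the set where $2^i\le\max(j+1,-k)<2^{i+1}$ is a union of two rectangles. On them $j-k\in[2^i,2^{i+2}]$, so $1/(j-k)$ is within $C(3/5)^r$ of a Taylor polynomial in $j-k$ of degree less than $r$. Outside these rectangles, $1/(j-k)\le2^{-r}$. Hence the matrix $(1/(j-k))$ is entrywise within $C(3/5)^r$ of a matrix of rank at most $2r^2$.

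It follows that $PQP^\perp$ is within $Ce^{2L}(3/5)^r$, in Hilbert--Schmidt norm, of an operator of rank at most $4Lr^2$. All its singular values are also at most $1$, so their sum is at most $CL^3$.
\end{proof}

For the rest of this section, $\kappa\ge L^3$. The operator $G$ is either $\an(g)$ or $\an^\dagger(g)$ with $\|g\|\le1$, or else $\Gamma(K)$, where $K$ is a contraction such that
\begin{equation}\label{tame}
\|[K,z]\|_1\le\kappa,\qquad\|[K,Q_u]\|_1\le\kappa\quad\text{for all }u\in\UU_{C_1L}.
\end{equation}

\subsection{Almost orthogonality}

For two indices $\omega$ and $\omega'$ from Proposition \ref{prop:cut}, put
\[
u=u_\omega,\quad u'=u_{\omega'},\quad n=l'-l,\quad\delta=(c'-d')-(c-d),\quad w=\bar uu'=z^ne^{\i\Im f_\delta}.
\]
The next lemma reflects the exclusion principle. The number of fermions between two curves cannot exceed the area between them, and for $q<1$ this is too few to account for the difference of the charges.

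\begin{lemma}\label{lem:orth}
We have
\[
\|A_\omega^\dagger\Gamma(\bar u)\,G\,\Gamma(u')A_{\omega'}\|\le\exp\Big(-(1-q)\frac{|\delta|}{\sqrt M}+C|\delta|^{1/2}+C\kappa\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $\delta\ne0$ and that $k+l$ and $k'+l'$ differ by at most one. Put $\Lambda=(\sum m^2|\delta_m|^2)^{1/2}$ and $\eta_m=m\delta_m/\Lambda$, so that $|\eta|=1$. The derivative of the phase of $w$ is $Y=n+\Lambda\Re f_\eta$. Let $\tau$ be the point nearest to $n/\Lambda$ in the interval $[-\|\Re f_\eta\|_\infty,\|\Re f_\eta\|_\infty]$, and put $h=\tau+\Re f_\eta$. Then $hY\ge0$ on $\T$. Moreover, $\|h\|_\infty$ and $\sum|m||h_m|$ are at most $C$.

\smallskip\noindent\textbf{I. Tilting.}
The operator $E=e^{-\tau-f_\eta}P+e^{\tau+\overline{f_\eta}}P^\perp$ commutes with $P$. Its inverse is obtained by changing the signs of $\tau$ and $\eta$. We have
\[
e^{\ip p\eta}A_d^+=e^{\Re\ip d\eta+|\eta|^2/2}A^+_{d+\eta},
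\]
and a similar identity for $A^-_c$. Hence \eqref{window} gives
\begin{equation}\label{gain}
\|\Gamma(E)A_\omega\|\,\|\Gamma(E^{-1})A_{\omega'}\|\le C\exp\big(-2\tau n-\Re\ip\delta\eta\big).
\end{equation}
It remains to bound the norm of $\Gamma((E^\dagger)^{-1}\bar u)\,G\,\Gamma(u'E)$. If $G$ is a creation or annihilation operator, we move it to the left or to the right, at the price of a factor $C$, and we take $K=1$. In all cases, then, we must bound $\|\Gamma(B)\|$ for $B=(E^\dagger)^{-1}\bar uKu'E\bar w$.

\smallskip\noindent\textbf{II. Calculus modulo the trace class.}
Put $Q=Q_w$, $\Delta=P-Q$, $v=e^{-\i\Im f_\eta}$ and $K_1=v\bar uKuv$. Then
\[
B=(Pe^h+P^\perp e^{-h})\,K_1\,(e^{-h}Q+e^hQ^\perp).
\]
Write $X_1\equiv X_2$ if $\|X_1-X_2\|_1\le C\kappa$. By \eqref{tame}, the contraction $K_1$ commutes with $P$ and with $h$ up to $\equiv$. By Lemma \ref{lem:comm}, the operators $P$, $Q$ and $h$ commute pairwise up to $\equiv$.

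Reordering a monomial of degree $j$ in these three operators costs at most $j^2C^j\kappa$ in trace norm. So two entire power series in $P,Q,h$ are $\equiv$ if they agree for commuting variables with $P^2=P$ and $Q^2=Q$. For such variables the two outer factors of $B$ multiply to $e^{2h\Delta}$, and $\Delta^3=\Delta$. Thus $B\equiv K_1\exp(2\Delta h\Delta^2)$. By \eqref{expand},
\begin{equation}\label{loss}
\log\|\Gamma(B)\|\le2\|\Delta h\Delta\|_1+C\kappa\le2\big\||h|^{1/2}\Delta\big\|_{\rm HS}^2+C\kappa.
\end{equation}

\smallskip\noindent\textbf{III. The area between the curves.}
The kernel of $\Delta$ is $(1-w(z)\overline{w(z')})/(1-z\overline{z'})$. For $z=e^{\i\varphi}$ we therefore have
\[
\int|\Delta(z,z')|^2\,dz'=\frac1{2\pi}\int_{-\pi}^\pi\frac{\sin^2\big(\frac12\int_0^\psi Y(\varphi+\psi')\,d\psi'\big)}{\sin^2(\psi/2)}\,d\psi\le|Y(\varphi)|+C\big(1+\|Y'\|_\infty\big)^{1/2}.
\]
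To see the inequality, split the integral at $|\psi|=(1+\|Y'\|_\infty)^{-1/2}$. On the inner part the numerator is at most $\sin^2(Y(\varphi)\psi/2)+\|Y'\|_\infty\psi^2/4$, and $\frac1{2\pi}\int_{\mathbb R}\sin^2(Y\psi/2)(\psi/2)^{-2}d\psi=|Y|$. On the outer part we bound the numerator by $1$.

Now $\|Y'\|_\infty\le C|\delta|$, and
\[
2\int|h||Y|=2\int hY=2\tau n+\frac1\Lambda\sum_mmq^m|\delta_m|^2,\qquad\Re\ip\delta\eta=\frac1\Lambda\sum_mm|\delta_m|^2.
\]
When we combine \eqref{gain} and \eqref{loss}, the terms $2\tau n$ cancel. The main term that remains is at most $-(1-q)\Lambda^{-1}\sum m|\delta_m|^2$. Since $\Lambda^2\le M\sum m|\delta_m|^2$, the lemma follows.
\end{proof}

\subsection{The cost of a Gaussian operator}

\begin{proposition}\label{prop:gauss}
We have $\cost_{N,\,Ce^{-L}}(W^\dagger GW)\le\exp(CL^{3/2}\kappa)$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:cut} to both copies of $W$. By Lemma \ref{lem:orth}, the pairs $(\omega,\omega')$ with $|\delta|>C_2L^{1/2}\kappa$ contribute at most $e^{-L}$ in total, if $C_2$ is large. For each of the other pairs we must treat
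\[
A_\omega^\dagger\,\big[\Gamma(\bar u)G\Gamma(u)\,\Gamma(e^{\i\Im f_\delta})\big]\,\Gamma(z^n)\,A_{\omega'}.
\]
The bracket is $\Gamma(K')$, possibly preceded by one creation or annihilation operator. Here $K'$ is a contraction with $\|[K',P]\|_1\le CL^{1/2}\kappa$.

Write $K'=K_0+R$, where the contraction $K_0$ is the block diagonal part with respect to $P$. Apply \eqref{expand} with singular value decompositions of the two blocks of $R$. Every term is a coefficient times an elementary tensor of norm at most $1$. The coefficients sum to at most $e^{\|R\|_1}$. The terms with more than $r$ creation operators have total norm at most $\exp(e\|R\|_1-r)$. We discard them for $r=\lceil C_3L^{1/2}\kappa\rceil$, and for large $C_3$ the total error is at most $e^{-L}$. A possible extra factor $\an$ or $\an^\dagger$ is a sum of two elementary tensors. Each remaining term changes the number of particles in $\hh_-$ by at most $r+1$.

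The operator $\Gamma(z^n)$ moves $|n|\le N$ modes across the cut. It is a sum, over the subset of these modes that is occupied, of elementary tensors of norm at most $1$. The range of $A_{\omega'}$ has $l'$ particles in $\hh_-$, and that of $A_\omega$ has $l=l'-n$. So only the subsets that omit at most $r+1$ modes contribute, and there are at most $(N+1)^{r+1}$ of them.

Finally, $A_\omega$ and $A_{\omega'}$ are elementary tensors of norm at most $1$. The total weight is at most $e^{CL^2}\cdot2e^{CL^{1/2}\kappa}(N+1)^{r+1}$, as required.
\end{proof}

\begin{definition}\label{def:elem}
An \emph{elementary operator of level $L$} is one of
\[
\an(g),\qquad\an^\dagger(g),\qquad\Gamma(v),\qquad\Gamma(Q_uv_1Q_u+Q_u^\perp v_2Q_u^\perp),
\]
where $\|g\|\le1$, $u\in\UU_L$, and $v,v_1,v_2$ have degree and size at most $L$. A \emph{word} is a product of elementary operators.
\end{definition}

By Lemma \ref{lem:comm}, the contractions in this definition satisfy \eqref{tame} with $\kappa=CL^3$. So an elementary operator $G$ of level $L$ satisfies
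\begin{equation}\label{elemcost}
\cost_{N,\,Ce^{-L}}(W^\dagger GW)\le\exp(CL^{9/2}).
\end{equation}

The cost is also submultiplicative. Let $X_1,\dots,X_r$ be contractions, each changing the number of particles by at most one. Then
\begin{equation}\label{product}
\cost_{N,\,(1+\eps)^r-1}(X_1\cdots X_r)\le\prod_{i=1}^r(N+r+1)\,\cost_{N+r,\,\eps}(X_i).
\end{equation}
Indeed, we may insert $\Pi_{N+r}$ between the factors, and this projection is a sum of $N+r+1$ tensor products of projections.

\section{Local operators in the spectral variables}\label{sec:local}

\subsection{Generators}

Put $\beta_y=(1-s^2q^{n_y})b_y$, and consider the bounded operators
\[
Z(\alpha):=\exp\Big(\i\alpha\sum_{y\ge0}n_y\Big),\qquad\g:=\sum_{y\ge0}(-s)^yq^{n_0+\dots+n_{y-1}}\beta_y.
\]
Write $X_x=\mathcal T^xX\mathcal T^{-x}$ for the translates of an operator $X$. Then
\begin{equation}\label{gen}
e^{\i\alpha n_x}=Z_x(\alpha)Z_{x+1}(-\alpha),\qquad\beta_x=\g_x+sq^{n_x}\g_{x+1}.
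\end{equation}
On the range of $\Pi_N$, any $f(n_x)$ is a combination of $N+1$ exponentials $e^{\i\alpha n_x}$, with coefficients at most $\|f\|_\infty$. So the operators $Z_x(\alpha)$, $\g_x$ and $\g_x^\dagger$ generate all local operators there.

The operator $\g$ sets one spectral variable to zero. Indeed, for $x_k\ge0$ the definition of $\Psi_x$ gives
\[
\Psi_x(z_1,\dots,z_{k-1},0)=\sum_{j=1}^kq^{k-j}(-s)^{x_j}\,\Psi_{x\setminus x_j}(z_1,\dots,z_{k-1}).
\]
With the normalization of $F_+$, this says that $F_+\g=(-1)^{k-1}\Gamma(P\bar zP)\an(1)F_+$ on $k$ particles. Since $f_d(0)=0$, we also have
\begin{equation}\label{Ag}
A_d^+\g=(-1)^{k-1}\,\Gamma(P\bar zP)\,\an(1)\,A_d^+.
\end{equation}

\subsection{The Cauchy identity}

For $s=0$ we have $F_+\ket x=\mm(x)^{-1/2}\,\V P_x$, where $P_x$ is the Hall--Littlewood polynomial with parameter $q$. The Cauchy identity \cite[III.(4.4)]{Mac} states that
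\[
\sum_{x_1\ge\dots\ge x_k\ge0}\ \prod_{y\ge1}(q;q)_{n_y}\,P_x(z)\overline{P_x(z')}=\prod_{i,j}\frac{1-qz_i\overline{z_j'}}{1-z_i\overline{z_j'}}.
\]
Multiply by $\V(z)\overline{\V(z')}$, and recall that $\det[(1-z_i\overline{z'_j})^{-1}]$ is the kernel of $\Gamma(P)$. We get
\begin{equation}\label{cauchy}
F_+\,\Xi_+\,F_+^\dagger=e^{-\ip p{p'}}\circ\Gamma(P),
\end{equation}
with $\Xi_+=1/(q;q)_{n_0}$. Here $\circ$ multiplies the kernel by a function of the outgoing charges $p$ and the incoming charges $p'$.

By Proposition \ref{prop:W}, the range of the isometry $e^{|p|^2/2}F_+$ does not depend on $s$. So \eqref{cauchy} holds for every $s$, with an operator $\Xi_+$ that is unitarily equivalent, in each sector, to the one above. The unitary map $F(z)\mapsto F(\bar z)\prod_i\bar z_i^2$ sends $\Lambda^l\hh_+$ onto $\Lambda^l(\bar z\hh_-)$ and conjugates the charges. It yields in the same way an operator $\Xi_-$ on $\HH_-$ with
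\[
F_-\Xi_-F_-^\dagger=e^{-\ip{p'}p}\circ\Gamma(P'),
\]
where $P'$ projects onto $\bar z\hh_-$. The operator $\Xi:=\Xi_+\otimes\Xi_-$ preserves the number of particles on each side, and
\begin{equation}\label{Xi}
1\le\Xi\le(q;q)_\infty^{-2}.
\end{equation}

\begin{lemma}\label{lem:szego}
Let $S_\sigma=e^{f_\sigma}Pe^{-\overline{f_\sigma}}$, acting on $\hh_+$. Then $\|\Gamma(S_\sigma)\|\le e^{q|\sigma|^2/2}$. The same bound holds for $S'_\sigma=e^{\overline{f_\sigma}}P'e^{-f_\sigma}$, acting on $\hh_-$.
\end{lemma}

\begin{proof}
Let $T$ be multiplication by $f_\sigma$ on $\hh_+$, so that $S_\sigma=e^Te^{-T^\dagger}$. The inverse of $S_\sigma$ is $Pe^{\overline{f_\sigma}-f_\sigma}P$, which is a contraction. Thus $S_\sigma^\dagger S_\sigma\ge1$, and so $\|\Gamma(S_\sigma)\|^2\le\det(S_\sigma^\dagger S_\sigma)$.

The Pincus--Helton--Howe formula \cite{HH} states that $\det(e^Ae^Be^{-A}e^{-B})=e^{\operatorname{tr}[A,B]}$ whenever $[A,B]$ is of trace class. With $A=-T$ and $B=T^\dagger$, the determinant is $\exp\sum_mq^m|\sigma_m|^2$. The second claim follows by reflection.
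\end{proof}

\subsection{Decomposition into words}

\begin{proposition}\label{prop:local}
Let $X$ be $Z(\alpha)$ or $\g$, and let $|t|+|x|\le e^L$. On the range of $\Pi_N$, the operator $W(X\Xi)_x(t)W^\dagger$ is within $Ce^{-L}$ of a finite linear combination of words. The words have length at most $CL^2$ and level $CL$. The absolute values of the coefficients sum to at most $e^{CL^2}$.
\end{proposition}

\begin{proof}
We have $We^{\i tH}\mathcal T^xW^\dagger=\Gamma(e^{\i t\mathsf e}\xi^x)$, and $e^{\i t\mathsf e}\xi^x=z^xe^{\i\theta}$ with $|\theta_m|\le Ce^{L-|m|/C}$. Truncating $\theta$ at degree $CL$ changes this operator by at most $e^{-L}$ on $N$ particles. Conjugation by $\Gamma(u)$, for $u\in\UU_{CL}$, maps elementary operators of level $CL$ to elementary operators of level $CL$. We may therefore assume that $t=x=0$.

\smallskip\noindent\textbf{I. A Gaussian integral.}
Put
\[
\hat\Xi_+=\sum_{\mathbf j}\frac1{\mathbf j!}\,\hat p^{\,\mathbf j}\,\Xi_+\,(\hat p^{\,\mathbf j})^\dagger,
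\]
where the multi-index $\mathbf j$ involves only the charges with $m>M$. For large $C_0$ we have $\|\hat\Xi_+-\Xi_+\|\le e^{-L}$ on $N$ particles. The operator $\hat\Xi_+$ satisfies \eqref{cauchy} with only the first $M$ charges in the exponent. Define $\hat\Xi_-$ in the same way, and put $\hat\Xi=\hat\Xi_+\otimes\hat\Xi_-$. By Proposition \ref{prop:cut}, it suffices to treat
\begin{equation}\label{double}
\sum_{\omega,\omega'}\varrho_\omega\overline{\varrho_{\omega'}}\;\Gamma(u_\omega)\,A_\omega X\hat\Xi A_{\omega'}^\dagger\,\Gamma(\overline{u_{\omega'}}).
\end{equation}
Only pairs with $l=l'$ contribute. We move $X$ to the left of $A_\omega$. If $X=Z(\alpha)$, it becomes a phase. If $X=\g$, then by \eqref{Ag} it becomes the word $\pm\Gamma(P\bar zP+P^\perp)\an(1)$.

Let $\sigma$ have density $\pi^{-M}e^{-|\sigma|^2}$ on $\C^M$. We use the identity
\[
e^{-\ip{p-d'}{p'-d}}=\E\,e^{\ip{p-d'}\sigma-\ip\sigma{p'-d}}.
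\]
It gives, in each sector,
\[
A_d^+\hat\Xi_+(A_{d'}^+)^\dagger=\E\Big[e^{\ip{d'}d-|d|^2/2-|d'|^2/2-\ip{d'}\sigma+\ip\sigma d}\;\Gamma(S_\sigma)\Big].
\]
The scalar factor has modulus $e^{-|d-d'|^2/2+\Re\ip\sigma{d-d'}}$, whose expectation is at most $1$. By Lemma \ref{lem:szego}, the norm of the integrand, including the density, is at most
\[
\exp\Big(-\tfrac12\big(|d-d'|-|\sigma|\big)^2-\tfrac12(1-q)|\sigma|^2\Big).
\]
The left half-line gives a similar formula, with $c$, $c'$ and an operator $S'_{\sigma'}$. So, at the price of a total error $e^{-L}$ in \eqref{double}, we may restrict $|\sigma|$, $|\sigma'|$, $|c-c'|$ and $|d-d'|$ to be at most $CL$. We then replace the expectations by finite sums.

\smallskip\noindent\textbf{II. Expansion into words.}
Write $S_\sigma\oplus S'_{\sigma'}=K+R$, where
\[
K=Pe^{2\i\Im f_\sigma}P+P^\perp e^{-2\i\Im f_{\sigma'}}P^\perp,\qquad R=-Pe^{f_\sigma}P^\perp e^{-\overline{f_\sigma}}P-P^\perp e^{\overline{f_{\sigma'}}}(1-P')e^{-f_{\sigma'}}P^\perp.
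\]
The operator $\Gamma(K)$ is elementary of level $CL$. Cauchy's estimate on the circle $|z|=q^{-1/4}$ bounds the $j$-th Taylor coefficient of $e^{\pm f_\sigma}$ by $e^{CL}q^{j/4}$, and likewise for $\sigma'$. Hence $|R_{ij}|\le e^{CL-(|i|+|j|)/C}$.

Let $R_r$ be the compression of $R$ to the modes $|j|\le r$. Its singular values satisfy $\lambda_j\le e^{CL-j/C}$, so $\prod_j(1+\lambda_j)\le e^{CL^2}$. Also $\|R-R_r\|_1\le e^{CL-r/C}$. Take $r=\lceil C_4L^2\rceil$ with $C_4$ large. By \eqref{expand}, replacing $R$ by $R_r$ changes \eqref{double} by at most $e^{-L}$. By \eqref{expand} again, $\Gamma(K+R_r)$ is a combination of words of length $O(L^2)$, with total weight at most $e^{CL^2}$.

The projection onto the sector $(k',l)$ is a finite average of phases times the elementary operators $\Gamma(e^{\i\alpha_1}P+e^{\i\alpha_2}P^\perp)$. Thus each term has become a combination of operators
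\[
\Gamma(u_\omega)\,(\text{word})\,\Gamma(\overline{u_\omega})\cdot\Gamma(u_\omega\overline{u_{\omega'}}).
\]
The conjugated word is a word of level $CL$. The last factor is elementary of level $CL$, because $l=l'$ and $|c-c'|+|d-d'|\le CL$.
\end{proof}

\section{Operator entanglement}\label{sec:main}

We use the Lieb--Robinson bound for bounded nearest-neighbor interactions \cite{NSY}. It says that $\|O(t)-O_I(t)\|\le\eps$, where $O_I(t)$ is evolved only inside the interval $I=[-\ell,\ell]$, and $\ell=\lceil C(|t|+\log(2/\eps))\rceil$.

\begin{theorem}\label{thm:main}
For every local operator $O$ there is a constant $C$ such that, for all $t\in\mathbb R$, $N\ge1$, $\eps\in(0,1)$ and every cut,
\[
\cost_{N,\eps}(O(t))\le\exp\Big(C\log^{12}\frac{N+|t|+1}\eps\Big).
\]
\end{theorem}

\begin{proof}
If the cut lies outside $I$, the cost is at most $\|O\|$. Otherwise we translate the cut to the origin. Let $L$ be a large constant multiple of $\log((N+|t|+1)/\eps)$. By \eqref{gen} and \eqref{product}, it suffices to show that
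\[
\cost_{N,\,Ce^{-L}}(X_x(t))\le\exp(CL^{12})
\]
for $X\in\{Z(\alpha),\g\}$ and $|t|+|x|\le e^L$. Note that taking adjoints does not change the cost.

Apply Proposition \ref{prop:local}. To each elementary factor apply \eqref{elemcost}, with $L$ replaced by $C_5L^2$. For large $C_5$ the errors remain negligible after multiplication by the total weight $e^{CL^2}$. Each factor costs at most $\exp(CL^9)$, and each word has at most $CL^2$ factors. By \eqref{product},
\[
\cost_{N,\,Ce^{-L}}\big((X\Xi)_x(t)\big)\le\exp(CL^{11}).
\]
Since $Z(0)=1$, this also covers $\Xi_x(t)$ itself. Put $\gamma=(q;q)_\infty^2$. By \eqref{Xi},
\begin{equation}\label{neumann}
X=\gamma\,(X\Xi)\sum_{j\ge0}(1-\gamma\Xi)^j,\qquad\|1-\gamma\Xi\|\le1-\gamma.
\end{equation}
Truncate the series at $j\le CL$. Then use \eqref{product} once more, approximating each factor within $Ce^{-2L}$.
\end{proof}

The infinite temperature state $\E_\rho$, for $0<\rho<1$, is the product state in which each site holds $m$ particles with probability $(1-\rho)\rho^m$. It is stationary, and its density $\rho/(1-\rho)$ is arbitrary. With the norm $\|X\|_\rho^2=\E_\rho(X^\dagger X)$, operators form a Hilbert space that is a tensor product over the sites. Let $\lambda_1\ge\lambda_2\ge\dots$ be the Schmidt coefficients of $O(t)/\|O\|_\rho$ across a cut. The \emph{operator entanglement} is $S(t)=-\sum_j\lambda_j^2\log\lambda_j^2$.

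\begin{corollary}\label{cor:entropy}
For every nonzero local operator $O$ and every $\rho$ there is a constant $C$ such that $S(t)\le C\log^{12}(|t|+2)$ for all $t$ and every cut.
\end{corollary}

\begin{proof}
Here the constants may also depend on $\rho$. Given $\eps$, take $I$ as above. Choose $N\le C\ell$ so that $I$ contains more than $N-\deg O$ particles with probability at most $\eps^2$. Restrict the approximation of Theorem \ref{thm:main} to vectors with no particles outside $I$, and multiply it by $\Pi_N$ on both sides. The result is an operator on $I$ that is within $C\eps$ of $O(t)$ in the norm $\|\cdot\|_\rho$. Its Schmidt coefficients sum to at most
\[
\mathcal K(\eps)=\exp\Big(C\log^{12}\frac{|t|+2}\eps\Big).
\]
Hence $\sum_{j>J}\lambda_j^2\le C(\eps+\mathcal K(\eps)J^{-1/2})^2$ for all $J$.

Take $\eps=2^{-i}$ and $J_i=\lceil4^i\mathcal K(2^{-i})^2\rceil$ for $i\ge1$. The mass beyond $J_i$ is then at most $C4^{-i}$. Grouping the indices into the blocks between consecutive $J_i$ gives $S(t)\le C\sum_i4^{-i}(i+\log J_i)$, which is the claim.
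\end{proof}

\section{Application to classical simulation}\label{sec:alg}

The state $e^{-\i tH}\psi$ is typically highly entangled. By Theorem \ref{thm:main}, the vector $O(t)\psi$ is not, if $\psi$ is not. We compute this vector by applying the elementary factors one after another.

A \emph{matrix product state} (MPS) of bond dimension $\chi$ on an interval is a vector whose coefficients are products of $\chi\times\chi$ matrices, one for each site, indexed by the occupation numbers. Matrix product operators (MPO) are defined in the same way. Their sums, products, inner products and Schmidt decompositions can be computed in polynomial time. We count arithmetic operations, and we regard $q$, $s$, $t$ and the data defining $O$ as given numbers.

\begin{theorem}\label{thm:alg}
There is an absolute constant $a$ with the following property. Let $O$ be a local operator that conserves the number of particles. Let $\psi$ be a unit MPS of bond dimension at most $N$, with at most $N$ particles, all in $[-N,N]$. Then an MPS within $\eps$ of $O(t)\psi$ can be computed deterministically in time
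\[
\exp\Big(C\log^a\frac{N+|t|+1}\eps\Big).
\]
\end{theorem}

In particular, we can compute $\langle\psi|O(t)|\psi\rangle$. In a configuration, only the number-conserving part of a local operator contributes to its expectation. For an infinite configuration with bounded occupation numbers, the Lieb--Robinson bound lets us take $N=O(|t|+\log(2/\eps))$. This gives the third result of the introduction.

\subsection{Fermion operators as matrix product operators}

Let $\Pi^\ell$ project onto the configurations with at most $\ell$ particles, all in $[-\ell,\ell]$.

\begin{lemma}\label{lem:loc}
\begin{enumerate}[\rm(1)]
\item We have $\|\an(z^j)W\Pi^\ell\|\le\exp(C\ell^2-|j|/C)$.
\item Let $F\in\FF$ be a unit vector with at most $T$ particles, all in the modes $|j|\le T$. If $\ell\ge CT^2$, then $\|(1-\Pi^\ell)W^\dagger F\|\le e^{-T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $W\ket x$ is a sum of $k!$ terms. Each term is a product of factors $\xi(z_i)^{x_j}$ and a function that does not depend on the positions. That function extends holomorphically in any one variable to a fixed annulus around $\T$, where it is bounded by $e^{Ck^2}$.

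For (1), shift the contour of the integrated variable, and note that the range of $\Pi^\ell$ has dimension at most $e^{C\ell^2}$. For (2), shift in each term the variable that carries the position of largest modulus, in the direction in which its factor decays. This gives $|\langle x|W^\dagger F\rangle|\le\exp(CT^2-\max_i|x_i|/C)$. Now sum over $x$.
\end{proof}

\begin{lemma}\label{lem:mpo}
If $\ell,|j|\le e^L$, then $W^\dagger\an(z^j)W\Pi^\ell$ is within $e^{-L}$ of an MPO that can be computed in time $\exp(CL^2)$.
\end{lemma}

\begin{proof}
For $\zeta\in\T$, put $\an[\zeta]F=F(\zeta,\cdot)=\sum_i\zeta^i\an(z^i)F$. By Lemma \ref{lem:loc}(1), $\|\an[\zeta]W\Pi^\ell\|\le C\ell^2$. By the same lemma, $\an(z^j)W\Pi^\ell$ is within $e^{-L}/2$ of the average of $\bar\zeta^j\an[\zeta]W\Pi^\ell$ over the roots of unity of some order at most $e^{CL}$. So it suffices to approximate $\an[\zeta]$.

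We use Borodin's branching rule \cite[\S3 and \S5]{Bor}. For nonnegative configurations it reads
\[
(1-q)\Psi_x(\zeta,z)=\sum_{x'}\mathsf F_{x/x'}(\zeta)\,\Psi_{x'}(z).
\]
Here $\mathsf F_{x/x'}$ is the partition function of one row of the higher spin six-vertex model. It is a product over sites of explicit weights, each depending only on the two occupation numbers at the site and on two edge variables in $\{0,1\}$. After translating by $\ell$ sites, we obtain an explicit MPO $\mathsf B(\zeta)$ of bond dimension $2$ such that
\[
\an[\zeta]W\Pi^\ell=\Gamma(g_\zeta)\,W\,\mathsf B(\zeta)\Pi^\ell,\qquad g_\zeta(z)=\frac{\zeta-z}{|z-q\zeta|}.
\]

The function $g_\zeta$ equals $\xi(\zeta)-\xi(z)$ times a function that is holomorphic and bounded away from $0$ and $\infty$ in a fixed annulus. Truncate the Laurent series of the latter in $\xi$ at degree $CL$. We get a Laurent polynomial $\tilde g_\zeta$ in $\xi$ with $\tilde g_\zeta/g_\zeta=1+O(e^{-C_6L})$, where $C_6$ is as large as we wish. Replacing $g_\zeta$ by $\tilde g_\zeta$ multiplies $\an[\zeta]W\Pi^\ell$ on the left by $\Gamma(\tilde g_\zeta/g_\zeta)=1+O(\ell e^{-C_6L})$, so the error is negligible.

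Up to a constant, $\tilde g_\zeta$ is a product of $O(L)$ factors of the form $\xi^{\pm1}$ or $(z-a)/(z-s)$. A root $a=\infty$ may be replaced by a large finite one. For each such factor $f$, the operator $W^\dagger\Gamma(f)W$ is a translation or the $q$-Hahn operator \eqref{hahn}. In both cases it is an explicit MPO of bond dimension $\ell+1$, whose bond variable is the number of particles crossing the bond. The product has bond dimension $(\ell+1)^{CL}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}

Put $L=2+\log((N+|t|+1)/\eps)$. Call a number \emph{polylogarithmic} if it is at most $CL^a$, and \emph{moderate} if it is at most $\exp(CL^a)$. Call a positive number \emph{small} if its inverse is moderate. The absolute exponent $a$ will increase finitely many times, as smaller errors are requested.

\smallskip\noindent\textbf{I. Reduction to words.}
The products $bb^\dagger$ and $b^\dagger b$ are functions of $n$, and the first has a bounded inverse. So $O$ is a polynomial in operators $f(n_x)$, $b_{x-1}^\dagger b_x$ and $b_x^\dagger b_{x-1}$. On at most $N$ particles, $b_{x-1}^\dagger b_x$ equals $1-q$ times the average of $e^{\i\alpha}Z_x(\alpha)HZ_x(-\alpha)$ over $\alpha\in\frac{2\pi}{2N+3}\Z$. Also, $H$ is close to $(e^{\i\tau H}-1)/(\i\tau)$ for small $\tau$, and $We^{\i\tau H}W^\dagger$ is close to an elementary operator.

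We therefore need Proposition \ref{prop:local} only for $X=Z(\alpha)$. Together with \eqref{neumann}, it approximates $WO(t)W^\dagger\Pi_N$ by a combination of words of polylogarithmic length and level, with moderate coefficients. In these words the functions $v,v_1,v_2$ have winding number zero. Each vector $g$ is a function $u$ times a trigonometric polynomial of polylogarithmic degree.

This expansion is effective. Its integrals are over regions of moderate diameter in dimension $O(L)$, and the integrands have moderate Lipschitz constants. So moderately many grid points suffice. The only other operations are singular value decompositions of the explicit finite matrices $R_r$.

\smallskip\noindent\textbf{II. Unitary factors.}
Consider $K=Q_ue^{\i\theta_1}Q_u+Q_u^\perp e^{\i\theta_2}Q_u^\perp$, and put $\kk=Q_u\theta_1Q_u+Q_u^\perp\theta_2Q_u^\perp$. The difference $P\theta_1^jP-(P\theta_1P)^j$ involves only modes of modulus at most $j\deg\theta_1$, and similarly for $\theta_2$. Comparing exponential series, we see that $K$ is within any small distance of $e^{\i\kk}+uR\bar u$. Here $R$ is a matrix of polylogarithmic size and norm at most $3$. Expand $\Gamma(e^{\i\kk}+uR\bar u)$ by \eqref{expand}.

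It remains to apply to $\psi$, with small error, a product of polylogarithmically many factors of the form $\an(g)$, $\an^\dagger(g)$ or $\Gamma(e^{\i\kk})$, each conjugated by $W$. We allow $\kk=\theta$, which covers the factors $\Gamma(v)$. Let $r$ be the number of factors. Split each $\Gamma(e^{\i\kk})$ into $J$ equal steps, and let $\psi_0=\psi,\psi_1,\psi_2,\dots$ be the exact intermediate vectors.

\smallskip\noindent\textbf{III. Two properties of the exact vectors.}
Let $T$ be a moderate number exceeding $N+r$, the norms $\|\kk\|$, and all the degrees and sizes above. By Taylor expansion, each $u$ is within $e^{-2T}$ of a trigonometric polynomial of degree $CT^2$. Hence each $e^{\i\tau\kk}$, for $0\le\tau\le1$, is within $CTe^{-2T}$ of a band matrix of bandwidth $CT^3$. By Lemma \ref{lem:loc}(1), every $W\psi_i$ is then within $Ce^{-T}$ of a vector with modes $|j|\le CT^4$. By Lemma \ref{lem:loc}(2), there is a moderate $\ell$, independent of $J$, such that
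\[
\|(1-\Pi^\ell)\psi_i\|\le Ce^{-T}\quad\text{for all }i.
\]

Next, the trace norm of any commutator of $e^{\i\tau\kk}$ is at most that of the corresponding commutator of $\kk$. By Lemma \ref{lem:comm}, $e^{\i\tau\kk}$ satisfies \eqref{tame} with a polylogarithmic $\kappa$. Up to a small error, this remains true after a translation by at most $\ell$ sites, as in the proof of Proposition \ref{prop:local}. Apply Proposition \ref{prop:gauss} and \eqref{product}. For any small $\delta$ we find a moderate $\mathcal K$ with the following property: across every cut, $\Pi^\ell\psi_i$ is within $\delta$ of a vector whose Schmidt coefficients sum to at most $\mathcal K$.

\smallskip\noindent\textbf{IV. The iteration.}
Put $\mathsf h=\Pi^\ell W^\dagger d\Gamma(\kk)W\Pi^\ell$. This operator has moderate norm, and
\[
\mathsf h=\sum_{i,j}\kk_{ij}\,\big(\an(z^i)W\Pi^\ell\big)^\dagger\big(\an(z^j)W\Pi^\ell\big).
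\]
By Lemmas \ref{lem:loc}(1) and \ref{lem:mpo}, we can compute MPOs within $\delta$ of $\mathsf h$, of $\Pi^\ell W^\dagger\an(g)W\Pi^\ell$ and of its adjoint, all in moderate time.

The algorithm keeps an MPS $\phi$, which starts as $\psi$. At each step it applies the MPO for the next fermion operator, or for the Euler step $1+\i\mathsf h/J$. It then compresses $\phi$ at each cut in turn, replacing every Schmidt coefficient $\lambda$ by $\max(\lambda-\vartheta,0)$, where $\vartheta=\delta^2/\mathcal K$.

This soft thresholding is $1$-Lipschitz \cite[Proposition 3.2]{BS}. It acts by a linear map on either one of the two sides, so it does not increase the ranks at the other cuts. If $\|\phi\|\le2$, it leaves at most $4/\vartheta^2$ coefficients. So the bond dimensions stay moderate.

A vector whose Schmidt coefficients sum to at most $\mathcal K$ is moved by at most $(\vartheta\mathcal K)^{1/2}=\delta$. By Step III, $\Pi^\ell\psi_i$ is moved by at most $3\delta$. Each thresholding therefore adds at most $3\delta$ to the error $\|\phi-\Pi^\ell\psi_i\|$.

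Let $\mathcal N=\ell T$, which bounds all the $\|\mathsf h\|$, and take $J\ge\mathcal N^2$. An Euler step has norm at most $1+1/J$, and its local error is at most $\mathcal N^2/J^2+C\mathcal Ne^{-T}/J$. There are at most $rJ$ steps. For $\delta\le1/J$, the total error is thus at most
\[
e^{Cr}\big(\mathcal N^2/J+\mathcal Ne^{-T}+J\ell\delta\big).
\]
Choose $T$, then $J$, then $\delta$, so that this is as small as required. In particular $\|\phi\|\le2$ throughout. Adding the results for the moderately many words gives the desired MPS. \qed

\begin{thebibliography}{KMPV}
\bibitem[ADM]{ADM} V. Alba, J. Dubail, M. Medenjak, \emph{Operator entanglement in interacting integrable quantum systems: the case of the Rule 54 chain}, Phys. Rev. Lett. 122 (2019), 250603.
\bibitem[BS]{BS} M. Bachmayr, R. Schneider, \emph{Iterative methods based on soft thresholding of hierarchical tensors}, Found. Comput. Math. 17 (2017), 1037--1083.
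\bibitem[BT]{BT} B. Beckermann, A. Townsend, \emph{On the singular values of matrices with displacement structure}, SIAM J. Matrix Anal. Appl. 38 (2017), 1227--1248.
\bibitem[BKP]{BKP} B. Bertini, P. Kos, T. Prosen, \emph{Operator entanglement in local quantum circuits I, II}, SciPost Phys. 8 (2020), 067 and 068.
\bibitem[BIK]{BIK} N. Bogoliubov, A. Izergin, N. Kitanine, \emph{Correlation functions for a strongly correlated boson system}, Nucl. Phys. B 516 (1998), 501--528.
\bibitem[B]{Bor} A. Borodin, \emph{On a family of symmetric rational functions}, Adv. Math. 306 (2017), 973--1018.
\bibitem[BCPS]{BCPS} A. Borodin, I. Corwin, L. Petrov, T. Sasamoto, \emph{Spectral theory for interacting particle systems solvable by coordinate Bethe ansatz}, Comm. Math. Phys. 339 (2015), 1167--1245. Numbering follows the corrected arXiv version.
\bibitem[DSY]{DSY} B. Doyon, H. Spohn, T. Yoshimura, \emph{A geometric viewpoint on generalized hydrodynamics}, Nucl. Phys. B 926 (2018), 570--583.
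\bibitem[D]{Dub} J. Dubail, \emph{Entanglement scaling of operators: a conformal field theory approach, with a glimpse of simulability of long-time dynamics in $1+1$d}, J. Phys. A 50 (2017), 234001.
\bibitem[F]{Fra} R. Frassek, \emph{The non-compact XXZ spin chain as stochastic particle process}, J. Phys. A 52 (2019), 335202.
\bibitem[HH]{HH} J. W. Helton, R. Howe, \emph{Integral operators: commutators, traces, index and homology}, Lecture Notes in Math. 345, Springer, 1973, 141--209.
\bibitem[KMPV]{KMPV} K. Klobas, M. Medenjak, T. Prosen, M. Vanicat, \emph{Time-dependent matrix product ansatz for interacting reversible dynamics}, Comm. Math. Phys. 371 (2019), 651--688.
\bibitem[K]{Kor} V. Korepin, \emph{Dual field formulation of quantum integrable models}, Comm. Math. Phys. 113 (1987), 177--190.
\bibitem[LW]{LW} H. Landau, H. Widom, \emph{Eigenvalue distribution of time and frequency limiting}, J. Math. Anal. Appl. 77 (1980), 469--481.
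\bibitem[M]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem[NSY]{NSY} B. Nachtergaele, R. Sims, A. Young, \emph{Quasi-locality bounds for quantum lattice systems I}, J. Math. Phys. 60 (2019), 061101.
\bibitem[Pov]{Pov} A. Povolotsky, \emph{On the integrability of zero-range chipping models with factorized steady states}, J. Phys. A 46 (2013), 465205.
\bibitem[Poz]{Poz} B. Pozsgay, \emph{Square-root growth of operator entanglement in an integrable brickwork circuit}, arXiv:2609.39401.
\bibitem[PP]{PP} T. Prosen, I. Pi\v zorn, \emph{Operator space entanglement entropy in a transverse Ising chain}, Phys. Rev. A 76 (2007), 032316.
\bibitem[PZ]{PZ} T. Prosen, M. \v Znidari\v c, \emph{Is the efficiency of classical simulations of quantum dynamics related to integrability?}, Phys. Rev. E 75 (2007), 015202.
\bibitem[TD]{TD} F. Tonetto, J. Dubail, \emph{Free fermion models with an operator entanglement growing as $O(\sqrt t)$}, arXiv:2610.05995.
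\bibitem[V]{Vid} G. Vidal, \emph{Efficient simulation of one-dimensional quantum many-body systems}, Phys. Rev. Lett. 93 (2004), 040502.
\end{thebibliography}

\end{document}
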